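\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Lubell mass and induced partially ordered sets in grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathrm{P}}
\newcommand{\e}{\mathrm{E}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $P$ is a partially ordered set with $m$ elements and $n\geq \max(2,\dim P)$, then every subset of the grid $[k]^n$ with no induced copy of $P$ has Lubell mass at most $2^{m^{1/2+o(1)}}(1+\log k/\log n)$, and size at most $2^{m^{1/2+o(1)}}$ times the width of the grid. Both the exponent $1/2$ and the dependence on $k$ and $n$ are best possible. This confirms a conjecture of Tomon in a stronger form. The main step is a Marcus--Tardos theorem for permutation matrices of any dimension $d\leq m$, with a constant that does not depend on $d$.
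\end{abstract}

\section{Introduction}

The \emph{grid} $[k]^n$ is the set of vectors with $n$ entries from $[k]=\{1,\ldots,k\}$, ordered so that $x\leq y$ if and only if $x_i\leq y_i$ for every $i$. The grid $[2]^n$ is the hypercube. A \emph{layer} of the grid consists of the vectors with a given sum, and the size of the largest layer is the \emph{width} $w(k,n)$. A family $\f\subseteq[k]^n$ contains an \emph{induced copy} of a poset $P$ if there is a map $\psi:P\longrightarrow\f$ such that $x\leq_P y$ if and only if $\psi(x)\leq\psi(y)$. The \emph{dimension} $\dim P$ is the least number of linear orders whose intersection is $P$. It is at most $|P|$, and no grid with fewer than $\dim P$ coordinates contains an induced copy of $P$.

In this paper we ask how large a subset of a grid can be if it has no induced copy of $P$. Besides its size, we shall measure $\f$ by its \emph{Lubell mass}
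$$l(\f)=\sum_{\text{layers }L}\frac{|\f\cap L|}{|L|}.$$
For the hypercube, Methuku and P\'alv\"olgyi \cite{mp} proved that $|\f|/w(2,n)$ is bounded in terms of $P$. M\'eroueh \cite{meroueh} showed that even $l(\f)$ is bounded, as conjectured by Lu and Milans \cite{lumilans}. Tomon \cite{tomon} extended the first of these results to all grids. He observed that the second does not extend as it stands, and proposed the following substitute.

\begin{conjecture}[Tomon \cite{tomon}]
\label{conj}
For every poset $P$ there exists $C(P)$ such that if $k\geq2$, $n\geq\dim P$ and $\f\subseteq[k]^n$ has no induced copy of $P$, then $l(\f)\leq C(P)\log k$.
\end{conjecture}

There is also the question of how the constants grow with $P$. The proofs in \cite{mp,meroueh,tomon} give constants that are at least exponential in $|P|$, while a construction of Fox \cite{fox} shows that in grids they must sometimes be $2^{\Omega(\sqrt{|P|})}$ (see \cite{tomon}). Tomon \cite{tomonheight} obtained polynomial bounds on $|\f|/w(k,n)$ when $P$ has bounded height and $n>2|P|$. Our main result proves Conjecture \ref{conj} and determines the exponent for general posets.

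\begin{theorem}
\label{main}
For every $\epsilon>0$ the following holds for all sufficiently large $m$. Let $P$ be a poset with at most $m$ elements, let $k\geq 2$ and let $n\geq\max(2,\dim P)$. If $\f\subseteq[k]^n$ has no induced copy of $P$, then
$$|\f|\leq \exp(m^{1/2+\epsilon})\,w(k,n)\qquad\text{and}\qquad l(\f)\leq\exp(m^{1/2+\epsilon})\left(1+\frac{\log k}{\log n}\right).$$
\end{theorem}

In particular, the conclusion of M\'eroueh's theorem holds as long as $k$ is bounded by a fixed power of $n$. The factor $1+\log k/\log n$ is needed for all $k$ and $n$, already for a poset with three elements. The exponent $1/2$ is needed already for $n=2$.

The results of \cite{mp,tomon} rest on a theorem about permutation matrices. A \emph{$d$-pattern} is a finite set $\Pi$ with $d$ linear orders $<_1,\ldots,<_d$. We say that $A\subseteq[k]^d$ \emph{contains} $\Pi$ if there is a map $\psi:\Pi\longrightarrow A$ such that $\psi(z)_i<\psi(z')_i$ whenever $z<_iz'$. Otherwise $A$ \emph{avoids} $\Pi$. Marcus and Tardos \cite{mt} for $d=2$, and Klazar and Marcus \cite{km} in general, proved that a set avoiding $\Pi$ has at most $c(\Pi)k^{d-1}$ elements. For patterns of size $m$, Fox \cite{fox} showed that $c(\Pi)=2^{O(m)}$ when $d=2$, and Geneson and Tian \cite{gt} showed that $c(\Pi)=2^{O_d(m)}$. For \emph{almost all} $2$-patterns, Cibulka and Kyn\v{c}l \cite{ck} obtained $\exp(m^{2/3+o(1)})$, and Geneson \cite{geneson} recently obtained $\exp(O(\sqrt m\log^{5/2}m))$. Since the dimension of a poset can be linear in its size, we need a bound that holds for all patterns and is uniform in $d$.

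\begin{theorem}
\label{patterns}
For every $\epsilon>0$ the following holds for all sufficiently large $m$. If $2\leq d\leq m$ and $A\subseteq[k]^d$ avoids a $d$-pattern of size $m$, then $|A|\leq\exp(m^{1/2+\epsilon})k^{d-1}$.
\end{theorem}

The plan of the paper is as follows. Section \ref{windows} introduces a way of choosing a random part of a grid. In Section \ref{cylinders} we embed a pattern in a set whose complement consists of sparse cylinders and a very small remainder. In Section \ref{constant} we deduce that sets of constant density contain every pattern, and in Section \ref{patternproof} we prove Theorem \ref{patterns}. The strategy of treating dense sets first is due to Cibulka and Kyn\v{c}l \cite{ck}. Section \ref{increasing} provides the tools for passing from size to Lubell mass, and Theorem \ref{main} is proved in Section \ref{mainproof}. The lower bounds are in Section \ref{lower}.

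\section{Minors and windows}
\label{windows}

Logarithms are natural, $[a,b]$ is the set of integers from $a$ to $b$, and $\one$ is the all-ones vector. The density of a subset $A$ of a grid is denoted by $\dens(A)$. In Sections \ref{windows} to \ref{patternproof} we fix $\epsilon\in(0,1/100)$, assume that $m$ is large in terms of $\epsilon$, and fix a $d$-pattern $\Pi$ of size $m$ with $2\leq d\leq m$.

Let $A\subseteq[k]^d$, and choose $U$ disjoint intervals $I^i_1<\cdots<I^i_U$ in each coordinate $i$. The set of $w\in[U]^d$ such that $\prod_iI^i_{w_i}$ meets $A$ is called a \emph{minor} of $A$ of \emph{side} $U$. If a minor of $A$ contains $\Pi$, then so does $A$.

\begin{lemma}
\label{mixture}
Let $\nu$ be a product probability measure on $[k]^d$ whose marginals have no atom larger than $1/U$. Then every $A\subseteq[k]^d$ has a minor of side $U$ and density at least $\nu(A)$.
\end{lemma}

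\begin{proof}
The distributions with no atom larger than $1/U$ form a polytope whose vertices are the uniform distributions on $U$-sets. So $\nu$ is an average of uniform measures on products of $U$-sets, and one of these gives $A$ measure at least $\nu(A)$.
\end{proof}

Identify $[V^H]$ with the strings of $H$ digits from $[V]$, in lexicographic order. Let $a\in[0,H-1]^d$. A \emph{window of scale $a$} in $[V^H]^d$ is a box obtained by prescribing the first $a_i$ digits in coordinate $i$, for each $i$. The next digit in each coordinate divides the window into $V^d$ sub-boxes, indexed by $[V]^d$. Those that meet $A$ form a minor of $A$, which we call its \emph{trace} on the window.

Let $L\geq1$ and $H\geq300L\log m$. The \emph{random scale} with parameter $L$ is the vector $a$ with $a_i=a_0-\xi_i$. Here $a_0$ is uniform in $[0,H-1]$, each $\xi_i$ is the integer part of an exponential variable of mean $L$, and these variables are independent. The use of exponential shifts comes from Miller, Peng and Xu \cite{mpx}. We call $a$ \emph{valid} if all $a_i\geq0$. An invalid scale has $a_0<H/100$ or some $\xi_i>H/100$, so
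\begin{equation}
\label{valid}
\pr(a\text{ is not valid})\leq 1/100+1/H+dm^{-3}\leq0.02.
\end{equation}

\section{Avoiding sparse cylinders}
\label{cylinders}

Let $b=\lceil m^\epsilon\rceil$, $s=5b$, $R=\lceil1/\epsilon\rceil$, $B=m^3$ and $N=B^{Rs}$. In this section $S$ ranges over the subsets of $[d]$ with $1\leq|S|\leq3$. Our aim is the following lemma.

\begin{lemma}
\label{embedding}
Suppose that $Z\subseteq[N]^d$ and the sets $Z_S\subseteq[N]^S$ satisfy
$$\dens(Z)\leq m^{-1-\epsilon}\qquad\text{and}\qquad\sum_Sm^{1-1/|S|}\dens(Z_S)\leq m^{-\epsilon}.$$
Then $\{x\in[N]^d\backslash Z: x_S\notin Z_S\text{ for all }S\}$ contains $\Pi$.
\end{lemma}

We shall locate the points of $\Pi$ more and more precisely. A \emph{placement} consists, for each $i\in[d]$, of a partition of $\Pi$ into intervals of $<_i$, called \emph{$i$-blocks}, and an interval $I_u\subseteq[N]$ for each $i$-block $u$. For each $i$, these intervals must be disjoint and in the same order as the blocks. Blocks in different coordinates are regarded as distinct. We write $u_i(z)$ for the $i$-block containing $z$.

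A \emph{cell} $e$ of \emph{type} $S$ is a choice of one $i$-block for each $i\in S$, such that the chosen blocks have a common point. These blocks are the \emph{sides} of $e$, and their common points are the points of $e$. We let $|e|$ be the number of points of $e$, and put $\|e\|=|e|^{1-1/|S|}$. For $z\in\Pi$, the symbol $\sum_{e\sim z}$ denotes a sum over all cells, in which a cell is counted once for each of its sides that contains $z$.

The next lemma lets us make a random choice for every block while controlling all these sums. The factor $2$ in its last part does not depend on $d$, and this is what will allow us to avoid $Z$.

\begin{lemma}
\label{move}
Suppose that each block $u$ has a variable $\zeta_u$ with a distribution $\pi_u$ on a finite set, and each cell $e$ has a function $Y_e\geq0$ of the variables of its sides. Suppose that, when the variables are independent, $\sum_{e\sim z}\e(Y_e)\leq\gamma$ for all $z$, where $\gamma>0$. Then there is a random procedure for choosing the $\zeta_u$, which fails with probability at most $1/m$, such that
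\begin{enumerate}
\item if it succeeds, then $\sum_{e\sim z}Y_e=O(\gamma\log^3m)$ for all $z$;
\item for all $z$ and all values $y_1,\ldots,y_d$, the probability that it succeeds with $\zeta_{u_i(z)}=y_i$ for every $i$ is at most $2\prod_i\pi_{u_i(z)}(y_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the sides of each cell by their coordinates. If $e$ has at least $g$ sides, let $Y_e^g$ be the expectation of $Y_e$, under the product distribution, given the variables of its first $g$ sides. Let $\tau_g=6\gamma(54\log m)^{g-1}$.

We treat the blocks one at a time, in order of their coordinates. Let $\Lambda_g(z)$ be the sum $\sum_{e\sim z}Y_e^g$, restricted to the terms determined so far. Thus $\Lambda_0(z)\leq\tau_1/6$. We stop and declare failure as soon as $\Lambda_g(z)>\tau_{g+1}/6$ for some $g\in[3]$ and some $z$.

When we reach $u$, call a value of $\zeta_u$ \emph{bad} if, for some $g\in[3]$, the sum of $Y_e^g$ over the cells whose $g$th side is $u$ exceeds $\tau_g$. Let $q_u$ be the $\pi_u$-measure of the bad values. By Markov's inequality, for every $z$, the sum of the $q_{u_i(z)}$ over the blocks reached so far is at most $\sum_{g=1}^3\Lambda_{g-1}(z)/\tau_g\leq1/2$. We choose $\zeta_u$ according to $\pi_u$ conditioned on not being bad.

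Each step increases $\Lambda_g(z)$ by at most $3\tau_g$. Since $q_u\leq1/2$, the conditional expectations of these increases add up to at most $2\cdot\tau_g/6$. Using $e^x\leq1+2x$ for $0\leq x\leq1$, we find that the final value satisfies $\e\exp(\Lambda_g(z)/3\tau_g)\leq e^{2/9}<2$. So $\Lambda_g(z)$ exceeds $\tau_{g+1}/6=9\tau_g\log m$ with probability at most $2m^{-3}$, and we fail with probability at most $6m^{-2}$. If we succeed, then $\sum_{e\sim z}Y_e\leq\sum_{g=1}^3\Lambda_g(z)\leq\tau_4$.

Finally, consider the product of $1[\zeta_{u_i(z)}=y_i](1-q_{u_i(z)})/\pi_{u_i(z)}(y_i)$ over the blocks $u_i(z)$ treated so far. This is a nonnegative supermartingale starting at $1$. Since $\prod_i(1-q_{u_i(z)})\geq1/2$, the second statement follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{embedding}]
Let $f_S=1_{Z_S}+m^{-5}$. Given a placement and a cell $e$ of type $S$, the \emph{box} of $e$ is the product of the intervals of its sides, and $p_e$ is the mean of $f_S$ on this box. Call the placement \emph{$\gamma$-light} if $\sum_{e\sim z}\|e\|p_e\leq\gamma$ for all $z$. We start with a single block in each coordinate, with interval $[N]$. This placement is $6m^{-\epsilon}$-light.

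We perform $R$ rounds. Each round turns a $\gamma$-light placement into an $O(\gamma\log^7m)$-light one, and divides the length of each interval by a power of $B$ that is at most $B^s$. A round has three steps.

\emph{Step 1: shrinking the intervals.} For a block $u$, consider the following random choice. Pick $a_u\in[0,s-1]$ uniformly, cut $I_u$ into $B^{a_u}$ equal intervals, and keep one of them, chosen uniformly. After such choices, let $\bar p_e$ be the mean of $f_S$ on the new box of $e$. Cut each new interval into $B$ equal \emph{slots}, so that this box is cut into $B^{|S|}$ parts. Let $x_e$ be the average of $(p'-2\bar p_e)_+$ over these parts, where $p'$ is the mean of $f_S$ on the part.

Suppose first that the choices are independent. Then $\e(\bar p_e)=p_e$. To bound $\e(x_e)$, for $a\in[0,s]^S$ cut the old box of $e$ into $B^{a_i}$ equal parts in each direction $i$. Let $\Phi(a)$ be the average of $p\log p$, where $p$ runs over the means of $f_S$ on the resulting boxes. By convexity, $\Phi$ is increasing in each variable, and it lies between $p_e\log p_e$ and $p_e\log2$. The set $[0,s-1]^S$ is covered by at most $3s^{|S|-1}$ lines in direction $\one$. Summing along these lines, we see that $\Phi(a+\one)-\Phi(a)$ has average at most $(18/s)p_e\log m$. Since $(y-2x)_+\leq2(y\log(y/x)-y+x)$ for $x,y>0$, it follows that $\e(x_e)\leq(36/s)p_e\log m$.

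We now make the choices by Lemma \ref{move}, with $Y_e=\|e\|(\bar p_e+sx_e)$. If this succeeds, then for some $\gamma'=O(\gamma\log^4m)$,
\begin{equation}
\label{shrunk}
\sum_{e\sim z}\|e\|(\bar p_e+sx_e)\leq\gamma'\qquad\text{for all }z.
\end{equation}

\emph{Step 2: cutting the blocks.} Let $\lambda(u)$ be the sum of $\|e\|\bar p_e$ over the cells having $u$ as a side. Share each term equally among the points of $e$. This defines a measure $\omega$ on $u$ of total mass $\lambda(u)$. Give $z\in u$ the weight $\omega(z)/\lambda(u)+1/|u|$. Cut $u$ into consecutive \emph{pieces} by repeatedly removing the longest initial segment of weight at most $1/b$, or the first point if that segment is empty. Two consecutive pieces have total weight more than $1/b$, so there are at most $4b+1\leq s$ pieces. A piece $u'$ is either a single point, or satisfies $|u'|\leq|u|/b$ and $\omega(u')\leq\lambda(u)/b$.

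The pieces are the new blocks. Each new cell $e'$ comes from an old cell $e$ of the same type, and we write $e'\subseteq e$. Let $\alpha=1-1/|S|$, where $S$ is this type. There are at most $s^{|S|}$ cells $e'\subseteq e$, so by concavity
\begin{equation}
\label{children}
\sum_{e'\subseteq e}\|e'\|\leq s\|e\|.
\end{equation}
At most $s^{|S|-1}$ of them have a given piece $u'$ as a side. Again by concavity, the sum of $\|e'\|$ over these is at most
$$(s|e\cap u'|)^\alpha\leq\|e\|\left(1+s|e\cap u'|/|e|\right),$$
and it is at most $1\leq\|e\|$ if $u'$ is a single point. In both cases we obtain
\begin{equation}
\label{pieces}
\sum_e\ \sum_{e'\subseteq e\text{ with side }u'}\|e'\|\bar p_e\leq\lambda(u)+s\lambda(u)/b=6\lambda(u).
\end{equation}

\emph{Step 3: placing the pieces.} For each old block $u$, let $\zeta_u$ have the uniform distribution on $[0,B-s]$, and give the $t$th piece of $u$ the slot numbered $\zeta_u+t$. For an old cell $e$, let
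$$Y_e=\sum_{e'\subseteq e}\|e'\|(p_{e'}-2\bar p_e)_+.$$
A piece receives any given slot with probability at most $1/(B-s)$. So for independent choices, \eqref{children} gives $\e(Y_e)\leq2s\|e\|x_e$. By \eqref{shrunk}, Lemma \ref{move} applies with $2\gamma'$ in place of $\gamma$. If its procedure succeeds, then by \eqref{shrunk} and \eqref{pieces},
$$\sum_{e'\sim z}\|e'\|p_{e'}\leq12\sum_i\lambda(u_i(z))+\sum_{e\sim z}Y_e=O(\gamma'\log^3m).$$
This completes the round.

After $R$ rounds every block is a single point. We apply Lemma \ref{move} once more, with $\zeta_u$ uniform on $I_u$ and with $Y_e$ the value of $f_S$ at the chosen point. This yields a map $\psi:\Pi\longrightarrow[N]^d$ respecting all $d$ orders, such that
$$f_S(\psi(z)_S)=O_\epsilon(m^{-\epsilon}\log^{7R+3}m)<1$$
for all $z$ and $S$. Hence $\psi(z)_S\notin Z_S$.

It remains to avoid $Z$. Fix $z$, and consider the density of $Z$ in $\prod_iI_{u_i(z)}$, which we set to $0$ after a failure. Independent choices would preserve its expectation in Step 1 and in the final step, and would multiply it by at most $(B/(B-s))^d\leq3/2$ in Step 3. By the second part of Lemma \ref{move}, each of our $2R+1$ applications multiplies its expectation by at most $3$. So the probability that we fail, or that some $\psi(z)$ lies in $Z$, is at most $(2R+1)/m+3^{2R+1}m^{-\epsilon}<1$.
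\end{proof}

\section{Sets of constant density}
\label{constant}

We next show that a set of density $1/2$ has a trace to which Lemma \ref{embedding} applies. We need a concentration inequality, whose inductive proof follows the scheme of Kim and Vu \cite{kimvu}.

Let $x$ be uniform in $[N]^d$. For each $S\subseteq[d]$ of size $j$, let $g_S$ be a function of $x_S$ with values in a fixed Euclidean space, which has mean zero in each coordinate of $S$ when the others are fixed. Given $\eta>0$, call $x$ \emph{tame} for this family if $\sum_{S\supseteq T}\e(\|g_S\|^2\,|\,x_T)\leq\eta^2$ for every $T\subseteq[d]$.

\begin{lemma}
\label{tame}
For every positive integer $M$, the probability that $x$ is tame and $\|\sum_Sg_S(x)\|>(3M)^j\eta$ is at most $(d+2)^j4^{-M}$.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. For $j\geq1$, let $K=(3M)^{j-1}\eta$ and $D_l=\sum_{\max S=l}g_S$. The $D_l$ are martingale differences. Let $\Sigma=\sum_l\e(\|D_l\|^2\,|\,x_1,\ldots,x_{l-1})$.

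For fixed $x_l$, the function $D_l$ is the sum of a family indexed by $(j-1)$-sets. Also $\Sigma=\|\sum_{S'}G_{S'}\|^2$, where for each $(j-1)$-set $S'$ the vector $G_{S'}$ lists the functions $g_{S'\cup\{l\}}(x_{S'},\cdot)$ for $l>\max S'$, and has zeros for the other $l$. Here each function is given its mean square norm. A tame point is tame for all these $d+1$ families. By induction, outside an event of probability $(d+1)(d+2)^{j-1}4^{-M}$, a tame point has $\Sigma\leq K^2$ and $\|D_l\|\leq K$ for all $l$.

Stop the martingale just before the sum of its conditional variances exceeds $K^2$. Starting from time $0$, mark each time at which it is at distance at least $2K$ from its position at the previous mark. By Doob's inequality, each further mark occurs with conditional probability at most $1/4$. If the martingale is not stopped, has steps of norm at most $K$, and ends with norm more than $3MK$, then there are at least $M$ further marks. This has probability at most $4^{-M}$.
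\end{proof}

\begin{lemma}
\label{half}
There is an integer $U_0$ with $m\leq U_0\leq\exp(m^{1/4+3\epsilon})$ such that every $A\subseteq[U_0]^d$ of density at least $1/2$ contains $\Pi$.
\end{lemma}

\begin{proof}
Let $L=m^{1/4+\epsilon}$, $H=\lceil300L\log m\rceil$ and $U_0=N^H$. We use digits in base $N$. Let $f$ be the indicator function of the complement of $A$. Take the random scale $a$ and, if it is valid, a uniformly random window of that scale. For $x\in[N]^d$, let $g(x)$ be the mean of $f$ on the sub-box indexed by $x$. If $a$ is not valid, let $g=0$.

Write $g=\sum_{S\subseteq[d]}g_S$, where $g_S$ depends only on $x_S$ and has mean zero in each coordinate of $S$. This is the orthogonal decomposition of Efron and Stein \cite{es}. Let $W_j=\sum_{|S|\geq j}\|g_S\|_2^2$. We claim that
\begin{equation}
\label{weights}
\e(W_j)\leq L^{-j}\qquad\text{for all }j\geq1.
\end{equation}

Let $E^i_t$ be the operator that averages over all but the first $t$ digits of coordinate $i$, and let $E^i_{-1}=0$. The functions $f_h=\prod_i(E^i_{h_i}-E^i_{h_i-1})f$, for $h\in[0,H]^d$, are orthogonal and have sum $f$. For a valid $a$, the function $g_S$ is the restriction to the window of the sum of those $f_h$ with $h_i=a_i+1$ for $i\in S$ and $h_i\leq a_i$ for $i\notin S$. So $\|f_h\|_2^2$ contributes to the conditional expectation of $W_j$ given $a$ only if $\max_i(h_i+\xi_i)$ equals $a_0+1$ and is attained at least $j$ times.

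Write $h_i+\xi_i=\lfloor M_i\rfloor$, where $M_i-h_i$ is exponential with mean $L$. Condition on the indices of the $j-1$ largest $M_i$ and on the values of all the others, the largest of which we call $v$. By the memoryless property, the top $j-1$ variables are all less than $v+1$ with probability at most $L^{1-j}$. Independently, $a_0$ takes the required value with probability at most $1/L$. As $\sum_h\|f_h\|_2^2\leq1$, this proves \eqref{weights}.

We also have $\e(g_\emptyset)\leq1/2$. By \eqref{valid} and Markov's inequality, there is a window of valid scale with $g_\emptyset\leq3/4$ and $W_j\leq20L^{-j}$ for $j=1,2,3,4$. Fix such a window.

Let $M=\lceil5\log m\rceil$ and $\eta=(3M)^{-3}/20$. For $1\leq|T|\leq3$, let $Z_T$ be the set of $x_T$ with $\sum_{S\supseteq T,\,|S|\leq3}\e(g_S^2\,|\,x_T)>\eta^2$. Then $\sum_{|T|=j}\dens(Z_T)\leq3\eta^{-2}W_j$, and so
$$\sum_Tm^{1-1/|T|}\dens(Z_T)\leq60\eta^{-2}\left(L^{-1}+m^{1/2}L^{-2}+m^{2/3}L^{-3}\right)\leq m^{-\epsilon}.$$

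Let $Z$ be the set of $x$ such that $g(x)=1$ and $x_T\notin Z_T$ for all $T$. As $W_1\leq\eta^2$, each $x\in Z$ is tame for $(g_S)_{|S|=j}$ when $j=1,2,3$. Since $3/4+4/20<1$, one of the three sums $\sum_{|S|=j}g_S(x)$, or else $\sum_{|S|\geq4}g_S(x)$, exceeds $1/20$. By Lemma \ref{tame} and Chebyshev's inequality,
$$\dens(Z)\leq3(d+2)^34^{-M}+400W_4\leq m^{-1-\epsilon}.$$
By Lemma \ref{embedding}, the set $\{x:g(x)<1\}$ contains $\Pi$. This set is the trace of $A$ on the window.
\end{proof}

\section{Proof of Theorem \ref{patterns}}
\label{patternproof}

We shall pass from sparse sets to dense ones by an entropy argument. The principle that conditioning at a random stage leaves little correlation is familiar from Raghavendra and Tan \cite{rt}. We write $D(\mu\|\nu)$ for relative entropy, and $D(\mu)$ when $\nu$ is uniform.

Call a window in $[V^H]^d$ \emph{$i$-wide} if the projection of the trace of $A$ along coordinate $i$ has density at least $V^{-1/2}$ in $[V]^{d-1}$. Call it \emph{wide} if it is $i$-wide for some $i$. Let $C_0=40000$.

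\begin{lemma}
\label{dichotomy}
Let $U\geq m$, $V=U^{20}$, $L\geq1$, $H\geq300L\log m$ and $K=V^H$. If $A\subseteq[K]^d$ has density at least $K^{-1.1}$, then one of the following holds.
\begin{enumerate}
\item $A$ has a minor of side $U$ and density at least $U^{-C_0/L}$.
\item With probability at least $K^{-1.1}/50$, the random scale is valid and a uniformly random window of that scale is wide.
\end{enumerate}
If $A$ has density at least $K^{-1/2}$, then the first alternative holds.
\end{lemma}

\begin{proof}
Let $\dens(A)=K^{-\delta}$, and let $X$ be uniform in $A$. For $a\in[0,H]^d$, let $F(a)$ be the value of $D$ on the joint law of the first $a_i$ digits of $X_i$, for $i\in[d]$. Extend $F$ to $\Z^d$ by replacing each $a_i$ with the nearest element of $[0,H]$. Then $F$ increases from $0$ to $F^*=\delta H\log V$.

Let $G_i(a)=F(a+e_i)-F(a)$, where $e_i$ is the $i$th unit vector, and let $\Delta(a)=F(a+\one)-F(a)$. Since conditioning reduces entropy, $G_i$ is increasing in each $a_j$ with $j\neq i$. Hence
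$$0\leq\sum_iG_i(a)\leq\Delta(a)\leq\sum_iG_i(a+\one-e_i).$$
Let $\rho(a)=\sum_{t\in\Z}\prod_i\pr(\xi_i=t-a_i)$. Then $\rho(a+\one)=\rho(a)$ and $\rho(a+e_i)\leq e^{1/L}\rho(a)$. Telescoping in $t$, and then changing variables, gives
$$F^*=\sum_a\rho(a)\Delta(a)\leq e^{1/L}\sum_a\rho(a)\sum_iG_i(a).$$
Therefore $\sum_a\rho(a)(\Delta(a)-\sum_iG_i(a))\leq F^*/L$.

Now take the random scale, whose law is at most $\rho/H$. From here on, all events and expectations are restricted to valid scales. Consider the window containing $X$, and let $W\in[V]^d$ be the index of the sub-box containing $X$. Let $\mu$ be the law of $W$ given the window, let $\mu_i$ be its marginals, and let $\nu=\prod_i\mu_i$. Given $a$, the expectations of $D(\mu)$ and $D(\mu_i)$ are $\Delta(a)$ and $G_i(a)$. As $D(\mu\|\nu)=D(\mu)-\sum_iD(\mu_i)$, we obtain
\begin{equation}
\label{entropy}
\e D(\mu)\leq\delta\log V\qquad\text{and}\qquad\e D(\mu\|\nu)\leq(\delta/L)\log V.
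\end{equation}
Call a digit $y$ \emph{heavy} in coordinate $i$ if $\mu_i(y)>U^{-2}=V^{-0.1}$. Let $\Omega\subseteq[V]^d$ be the product set consisting of the points with no heavy digit.

Suppose first that $\pr(W\in\Omega)\geq0.06$. Then $\mu(\Omega)\geq0.03$ with probability at least $0.03$. By \eqref{entropy}, some such window has $D(\mu\|\nu)\leq55(\log V)/L$. Let $\mu'$ and $\nu'$ be $\mu$ and $\nu$ conditioned on $\Omega$. By the chain rule,
$$D(\mu'\|\nu')\leq D(\mu\|\nu)/\mu(\Omega)\leq(C_0/L)\log U.$$
Since $\mu'$ is supported on the trace of $A$, this trace has $\nu'$-measure at least $U^{-C_0/L}$. Also $\nu'$ is a product measure whose marginals have no atom larger than $U^{-2}/0.03\leq1/U$. So the first alternative holds by Lemma \ref{mixture}.

This case always occurs when $\delta\leq1/2$. Indeed,
$$D(\mu_i)=\sum_y\left(\mu_i(y)\log(V\mu_i(y))-\mu_i(y)+1/V\right),$$
and every term is nonnegative. Hence $1-\mu(\Omega)\leq D(\mu)/(0.9\log V-1)$, and so $\pr(W\in\Omega)\geq0.4$ by \eqref{valid} and \eqref{entropy}.

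Suppose now that $\pr(W\in\Omega)<0.06$. The positive part of $\log(V^d\mu(W))$ has expectation at most $1.1\log V+1$. By Markov's inequality and \eqref{valid}, we have $\mu(W)\leq V^{1.3-d}$ with probability at least $0.13$. So, with probability at least $0.03$, the window is such that the points $w\notin\Omega$ with $\mu(w)\leq V^{1.3-d}$ have total $\mu$-measure at least $0.04$.

For such a window there is an $i$ for which at least $(0.04/d)V^{d-1.3}$ points of the trace have a heavy $i$th digit. There are at most $V^{0.1}$ heavy digits, so the projection along $i$ has at least $(0.04/d)V^{d-1.4}\geq V^{d-1.5}$ points. The window is therefore wide. As the law of $X$ is at most $K^{1.1}$ times the uniform law, the second alternative holds.
\end{proof}

We finish with a recursion of the kind introduced by Marcus and Tardos \cite{mt}. First apply Lemma \ref{dichotomy} with $U=U_0$ and $L=2C_0\log U_0$, so that the minor has density at least $e^{-1/2}>1/2$. We may take any sufficiently large $H$. By Lemma \ref{half}, there is an integer $U_1\geq m$ with $\log U_1=O(\log^2U_0\log m)$ such that
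\begin{equation}
\label{root}
\text{if }V\in\{U_1,U_1^{20}\},\text{ every subset of }[V]^d\text{ of density at least }V^{-1/2}\text{ contains }\Pi.
\end{equation}

Now take $U=U_1$, $V=U_1^{20}$, $L=2C_0$, $H=\lceil300L\log m\rceil$ and $K=V^H$. Let $\beta(k)$ be the largest density of a subset of $[k]^d$ avoiding $\Pi$. By Lemma \ref{mixture}, $\beta$ is non-increasing.

Let $A\subseteq[Kk]^d$ avoid $\Pi$, and cut the grid into $k^d$ cubes of side $K$. Call a cube \emph{rich} if $A$ has density at least $K^{-1.1}$ in it. By \eqref{root}, every rich cube satisfies the second alternative of Lemma \ref{dichotomy}.

For a fixed valid scale, the windows of all the cubes tile $[Kk]^d$, and each line of windows in direction $i$ has at least $k$ members. Fewer than $V$ of these are $i$-wide. Otherwise, contracting $V$ of them in direction $i$ would give a minor of side $V$ and density at least $V^{-1/2}$, contrary to \eqref{root}. So the proportion of wide windows is at most $dV/k$. Averaging over the scale, the proportion of rich cubes is at most $50dVK^{1.1}/k$.

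The cubes that meet $A$ form a minor, so their proportion is at most $\beta(k)$. Thus
$$\beta(Kk)\leq K^{-1.1}\beta(k)+50dVK^{1.1}/k,$$
which implies that $Kk\,\beta(Kk)\leq(k\beta(k)+K^3)/2$. By induction $k\beta(k)\leq K^3$ when $k$ is a power of $K$, and so $\beta(k)\leq K^4/k$ for all $k$. Finally $\log K=O(m^{1/2+6\epsilon}\log^2m)$. As $\epsilon$ was arbitrary, this proves Theorem \ref{patterns}. \qed

\section{Increasing copies}
\label{increasing}

From now on $P$ is a poset on $[m]$, labelled so that $r<_Pr'$ implies $r<r'$. The constants implied by $O$, $\Omega$ and $\asymp$ are absolute.

Let $\G_1,\ldots,\G_J$ be subsets of a poset. An \emph{increasing copy} of $P$ consists of indices $j_1<\cdots<j_m$ and elements $y_r\in\G_{j_r}$ such that, for $r<r'$, we have $y_r\leq y_{r'}$ if and only if $r<_Pr'$. Theorem \ref{patterns} will control a single band of layers, and increasing copies will control the number of bands that matter. We begin with the hypercube. As in \cite{lumilans,meroueh}, an element of $P$ will be represented by its down-set.

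\begin{lemma}
\label{boolean}
Let $0\leq s_1\leq\cdots\leq s_J\leq N$, and let $\G_j$ consist of a proportion $\beta_j$ of the $s_j$-subsets of $[N]$. Let $K=16m^3$. If there is no increasing copy of $P$, then
$$\sum_{j=1}^J\beta_j\leq4m+2+6\sum_{j=2}^Je^{-(s_j-s_{j-1})/K}.$$
\end{lemma}

\begin{proof}
Call $j\geq2$ \emph{useful} if $s_j\leq N/2$ and $s_j-s_{j-1}\geq K(1+\log(1/\beta_j))$. Any other $j\geq2$ with $s_j\leq N/2$ has $\beta_j\leq e^{1-(s_j-s_{j-1})/K}$. We shall show that the useful $\beta_j$ have sum at most $2m$. This suffices, since the indices with $s_j>N/2$ are handled by taking complements and reversing both $P$ and the order of the families.

Suppose that there is a useful index, and order $[N]$ uniformly at random. Let $X=\{x_1,\ldots,x_m\}$ consist of the last $m$ elements, let $Y_i$ consist of the first $i$, and let $Y_i'$ consist of the $i$ elements just before $X$. Put
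$$X_r=\{x_{r'}:r'\leq_Pr\}\qquad\text{and}\qquad B_{j,r}=X_r\cup Y_{s_j-|X_r|}.$$
For useful $j<j'$, we have $B_{j,r}\subseteq B_{j',r'}$ if and only if $r\leq_Pr'$.

Go through the useful indices in order. If there have been $r-1$ successes so far, call $j$ a success if $B_{j,r}\in\G_j$. There are never $m$ successes. So it is enough to prove that each useful $j$ is a success with probability at least $\beta_j/2$.

Fix a useful $j$. For disjoint sets $A$ and $A'$, let $h(A,A')$ be the density of $\G_j$ among the $s_j$-sets that contain $A$ and miss $A'$. For $a,a'\leq s_j$, let $\Phi(a,a')$ be the average of $h\log h$ over the pairs of sizes $a$ and $a'$. Adding a uniformly random new element to $A$ or to $A'$ preserves the expectation of $h$. So $\Phi$ is increasing in both variables, and it lies between $\beta_j\log\beta_j$ and $0$. As $j$ is useful, there is an $i\in[s_{j-1},s_j-m]$ with
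$$\Phi(i+m,i+m)-\Phi(i,i)\leq2m\beta_j/K.$$

Let $h_0=h(Y_i,Y_i')$, and let $h_r=h(Y_i\cup X_r,\,Y_i'\cup(X\backslash X_r))$ for $r\in[m]$. Then $\e(h_r\,|\,Y_i,Y_i')=h_0$ and $\e(h_0)=\beta_j$, and so $\e(h_r\log(h_r/h_0))\leq2m\beta_j/K$. By Pinsker's inequality,
$$\e|h_r-h_0|\leq\beta_j\sqrt{4m/K}=\beta_j/2m.$$
Therefore $\e(\min_{r\in[m]}h_r)\geq\beta_j/2$. Now the first $i$ and the last $i+m$ positions of the ordering determine all earlier successes. Given these positions, $B_{j,r}\in\G_j$ with probability $h_r$. The result follows.
\end{proof}

To transfer this to grids we use product measures. From now on the entries of a vector lie in $[0,k-1]$, and its \emph{rank} is their sum. We shall use three standard facts.
\begin{itemize}
\item The sizes of the layers of a grid form a symmetric log-concave sequence \cite{anderson}.
\item A grid has the normalized matching property. Hence it has a random maximal chain whose element in each layer is uniformly distributed in that layer \cite{anderson}. We call such a chain \emph{regular}.
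\item The largest atom of a log-concave distribution on $\Z$ with standard deviation $\sigma$ is $\asymp1/(1+\sigma)$ \cite{bmm}.
\end{itemize}

For $t\leq0$, let $\nu_t(v)=e^{tv}/Q(t)$ on $[0,k-1]$, where $Q(t)=\sum_ve^{tv}$. Let $\ell(t)=e^{t/2}Q(t)$. If $X$ has law $\nu_t$, then $1-v/Q\leq\pr(X\geq v)\leq e^{tv}$. Summing over $v$ gives
\begin{equation}
\label{mean}
(Q-1)/2\leq\e(X)=(\log Q)'\leq Q-1.
\end{equation}
Also $\mathrm{Var}(X)\asymp\ell^2$. Indeed, if $e^t\leq1/2$ then both sides are $\asymp e^t$. If $e^t\geq1/2$, then the largest atom is $1/Q\leq2/3$, so the variance is bounded below and the third fact applies.

Fix $n\geq2$ and let
$$u(t)=\sqrt n\int_{-\infty}^t\ell=\sqrt n\sum_{v=0}^{k-1}\frac{e^{(v+1/2)t}}{v+1/2}.$$
Then $2\sqrt{ne^t}\leq u(t)\leq2\sqrt n\,\ell(t)$. Let $J=\lfloor u(0)\rfloor$, so that $J=O(\sqrt n\log k)$. Define $t_1<\cdots<t_J=0$ by $u(t_j)=ju(0)/J$, and put $\sigma_j=\sqrt n\,\ell(t_j)$. Note that $t_1\leq-\log n$.

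For $t\geq t_1$ we have $\sqrt{ne^t}\geq1/4$, because $u(t)\leq4\sqrt{ne^t}$ when $e^t\leq1/2$. So \eqref{mean} gives $(\log\ell)'\leq Q=u'/\sqrt{ne^t}\leq4u'$. It follows that
\begin{equation}
\label{spacing}
\sigma_j\geq j/2,\qquad\sigma_j\leq\sigma_{j+1}\leq e^8\sigma_j,\qquad t_{j+1}-t_j\asymp1/\sigma_j.
\end{equation}

\begin{lemma}
\label{domination}
If every element of $\f\subseteq[0,k-1]^n$ has rank at most $n(k-1)/2$, then $l(\f)=O\big(\sum_j\sigma_j\,\nu_{t_j}^n(\f)\big)$.
\end{lemma}

\begin{proof}
Let $W(s)$ be the size of the layer of rank $s$, and let $\pr_t(s)$ be its measure under $\nu_t^n$. This measure is uniform on each layer. So it suffices to find, for each $s\leq n(k-1)/2$, an index $j$ with $\pr_{t_j}(s)=\Omega(1/\sigma_j)$.

Choose $t$ so that $e^t=W(s-1)/W(s)$, or $e^t=1/n$ if $s=0$. By log-concavity, $-\log n\leq t\leq0$ and $s$ is a mode of $\pr_t$. If $t_j\leq t\leq t_{j+1}$, it follows that $\pr_t(s)=\Omega(1/\sigma_j)$. As a function of $t$, the second derivative of $\log\pr_t(s)$ is minus the variance of the rank, which is $O(\sigma_j^2)$ between $t_j$ and $t_{j+1}$. By \eqref{spacing}, one of $\pr_{t_j}(s)$ and $\pr_{t_{j+1}}(s)$ is $\Omega(\pr_t(s))$.
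\end{proof}

\begin{lemma}
\label{bands}
Let $N=\lfloor n/2\rfloor$. If $\h_1,\ldots,\h_J\subseteq[0,k-1]^N$ have no increasing copy of $P$, then
$$\sum_j\nu_{t_j}^N(\h_j)=O\left(m^{12}\left(1+\frac{\log k}{\log n}\right)\right).$$
\end{lemma}

\begin{proof}
Since $1\leq Q\leq k$, we may divide the values of $t$ into at most $1+4\log k/\log n$ ranges of the form $v\leq Q(t)<vn^{1/4}$, where $1\leq v\leq k$. We show that each range contributes $O(m^{12})$. We have $u(-\log2)\leq4\sqrt n$, and by \eqref{mean}, $u'\leq6\sqrt n(\log Q)'$ when $e^t\geq1/2$. So a range contains $O(n)$ of the $t_j$.

Fix a range. Let $a=\lceil v/4\rceil$, so that $1\leq a\leq k-1$, and let $p(t)=\nu_t(X\geq a)$. Then
$$p'(t)=\sum_{x<a\leq y}\nu_t(x)\nu_t(y)(y-x).$$
If $e^t\leq1/2$, then $a=1$ and $p'\geq\nu_t(0)\nu_t(1)\geq\ell^2/16$. Suppose that $e^t\geq1/2$. Since $a-1\leq Q/4$ and $Q\leq1/(1-e^t)$, we have $e^{t(a-1)}\geq3/4$, and so $\nu_t(X<a)\geq3a/4Q$. By \eqref{mean}, $\e(X)-a+1\geq Q/8$; here we use $Q\geq3/2$ if $a=1$, and $Q>4$ otherwise. Hence $p'\geq3a/32\geq\ell n^{-1/4}/50$. Combining the two cases with \eqref{spacing}, we find that whenever $t_{j-1}$ and $t_j$ lie in the range,
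\begin{equation}
\label{gaps}
w_j:=N(p(t_j)-p(t_{j-1}))=\Omega(\min(j,n^{1/4})).
\end{equation}

The law $\nu_t$ conditioned on $X<a$ is stochastically increasing in $t$, and so is $\nu_t$ conditioned on $X\geq a$. For each $i\in[N]$, take non-decreasing random sequences $(y^-_{ij})_j$ and $(y^+_{ij})_j$ with these laws at the times $t_j$, and take a uniform variable $U_i\in(0,1)$, all independently. For $B\subseteq[N]$, let $y_j(B)$ have $i$th entry $y^+_{ij}$ if $i\in B$, and $y^-_{ij}$ otherwise. For $j<j'$, we have $y_j(B)\leq y_{j'}(B')$ if and only if $B\subseteq B'$.

Let $B_j=\{i:U_i\leq p(t_j)\}$, so that $y_j(B_j)$ has law $\nu_{t_j}^N$. Condition on the sequences $y^\pm$ and on the sizes $s_j=|B_j|$. Then $B_j$ is a uniformly random $s_j$-set, and the families $\G_j=\{B:|B|=s_j,\ y_j(B)\in\h_j\}$ have no increasing copy of $P$. Apply Lemma \ref{boolean} and take expectations. The difference $s_j-s_{j-1}$ is binomial with mean $w_j$, so $\e(e^{-(s_j-s_{j-1})/K})\leq e^{-w_j/2K}$. By \eqref{gaps}, the range contributes at most
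$$4m+2+6\sum_{j\geq1}e^{-\Omega(j/K)}+O(n)e^{-\Omega(n^{1/4}/K)}=O(K^4).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{mainproof}

Adding a chain above $P$ does not change its dimension, so we may assume that $|P|=m$. Let $d=\max(2,\dim P)$, and let $\Pi$ consist of $d$ linear orders whose intersection is $P$. A copy of $\Pi$ in a product of $d$ chains is an induced copy of $P$. Let $c=\exp(m^{1/2+\epsilon/2})$. Theorem \ref{patterns} and Lemma \ref{mixture} give the following statement.
\begin{quote}
$(*)$ Let a product of $d$ chains carry a product probability measure whose marginals have no atom larger than $\alpha$. Then every subset with no induced copy of $P$ has measure at most $2c\alpha$.
\end{quote}

Like \cite{mp,tomon}, we shall average over products of chains. To bound the size of $\f$, divide the coordinates into $d$ groups of size at least $n/2d$. Choose independent regular chains in the corresponding grids, and weight each element of a chain by the density of its layer. The resulting product measure is on average the uniform measure on the grid, and its marginals have atoms $O(\sqrt d/(k\sqrt n))$. As $w(k,n)\asymp k^{n-1}/\sqrt n$, statement $(*)$ gives $|\f|=O(c\sqrt d)\,w(k,n)$.

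We turn to the Lubell mass. By Lemma \ref{domination}, and by symmetry for the upper half of the grid, it suffices to prove that
\begin{equation}
\label{goal}
\sum_j\sigma_j\,\nu_{t_j}^n(\f)=O\left(cm^{16}\left(1+\frac{\log k}{\log n}\right)\right).
\end{equation}
Fixing all but $d$ coordinates and applying $(*)$ gives $\nu_t^n(\f)\leq2c/Q(t)$. So the sum is at most $2c\sqrt nJ=O(cn\log k)$. This proves \eqref{goal} if $n<4(d+1)$.

Suppose then that $n\geq4(d+1)$. Set aside $N=\lfloor n/2\rfloor$ coordinates, and divide the others into $d+1$ groups of sizes $n_g\geq n/4(d+1)$. Choose independent regular chains for these groups. The points lying on all the chains can be written as $(y,s)$, where $y\in[0,k-1]^N$ and $s=(s_1,\ldots,s_{d+1})$ lists the ranks in the groups. Let $\gamma_j$ be the law of $s$ under $\nu_{t_j}^n$. Then $\nu_{t_j}^n(\f)$ is the average over the chains of
$$f_j=(\nu_{t_j}^N\times\gamma_j)\{(y,s)\in\f\}.$$
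We fix the chains, and bound $\sum_j\sigma_jf_j$.

The measure $\gamma_j$ is a product measure whose marginals have atoms $O(\sqrt d/\sigma_j)$. Let $M_{g,j}$ be the mean of $s_g$ under $\gamma_j$. Put $M_{g,j}=-\infty$ for $j<1$, and $M_{g,j}=\infty$ for $j>J$. For an integer $\rho\geq0$, say that $s_g$ is \emph{$\rho$-close} to $j$ if $M_{g,j-\rho}<s_g<M_{g,j+\rho}$.

Let $\phi=n_g\log Q$, so that $M_{g,j}=\phi'(t_j)$ and $\phi''\asymp n_g\ell^2$. If $j+\rho\leq J$, then the exponential Markov inequality gives
$$\gamma_j(s_g\geq M_{g,j+\rho})\leq\exp\left(-\int_{t_j}^{t_{j+\rho}}|t-t_j|\,\phi''(t)\,dt\right).$$
The corresponding bound, with the integral from $t_{j-\rho}$ to $t_j$, holds for the lower tail. By \eqref{spacing}, each gap between consecutive $t_i$ contributes $\Omega(n_g/n)$ to the integral. So for some absolute constant $\kappa>0$,
\begin{equation}
\label{tail}
\gamma_j(s_g\text{ is not $\rho$-close to }j)\leq2e^{-\kappa\rho/d}.
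\end{equation}

Let $\h_{j,\rho}$ be the set of $y$ such that $(y,s)\in\f$ for some $s$ whose entries are all $\rho$-close to $j$. Given $j$ and $(y,s)\in\f$, let $\rho\geq1$ be least such that all entries of $s$ are $\rho$-close to $j$. Then $y\in\h_{j,\rho}$, and some $s_g$ is not $(\rho-1)$-close to $j$. We fix $y$ and $s_g$, and apply $(*)$ to the remaining $d$ chains. Summing over $g$ and $\rho$ and using \eqref{tail}, we obtain
\begin{equation}
\label{oneband}
\sigma_jf_j=O(cd^{3/2})\sum_{\rho\geq1}e^{-\kappa(\rho-1)/d}\,\nu_{t_j}^N(\h_{j,\rho}).
\end{equation}

If $s_g$ is $\rho$-close to $j$ and $s_g'$ is $\rho$-close to some $j'\geq j+2\rho$, then $s_g<s_g'$. Consider the families $\h_{j,\rho}$ with $j$ in one residue class modulo $2\rho$. An increasing copy $y_1,\ldots,y_m$ of $P$ in these families would give points $(y_r,s^r)\in\f$ with $s^1,\ldots,s^m$ strictly increasing in every entry. These points would form an induced copy of $P$. So Lemma \ref{bands} applies to each residue class, the other families being taken to be empty. Hence
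$$\sum_j\nu_{t_j}^N(\h_{j,\rho})=O\left(\rho\,m^{12}\left(1+\frac{\log k}{\log n}\right)\right).$$
Since $\sum_\rho\rho e^{-\kappa(\rho-1)/d}=O(d^2)$ and $d\leq m$, summing \eqref{oneband} over $j$ gives \eqref{goal}. This completes the proof of Theorem \ref{main}. \qed

\section{Lower bounds}
\label{lower}

The first construction is a variant of one in \cite{tomon}, with the layers placed further apart.

\begin{lemma}
Let $P$ consist of a two-element chain and an element incomparable to both. For all $k,n\geq2$ there is a subset of $[k]^n$ with no induced copy of $P$ and with Lubell mass $\Omega(1+\log k/\log n)$.
\end{lemma}

\begin{proof}
We work in $[0,k-1]^n$. Let $a_j=n^{3j}$. For each $j\geq0$ with $a_{j+1}\leq k$, let $\f_j$ consist of the vectors of rank $a_{j+1}-1$ whose entries are all at least $a_j$. The density of $\f_j$ in its layer is
$$\prod_{i=0}^{n-2}\left(1-\frac{na_j}{a_{j+1}+i}\right)\geq1-\frac1n\geq\frac12.$$
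Each $\f_j$ is an antichain, and all its elements are below all elements of $\f_{j+1}$. So $\bigcup_j\f_j$ has no induced copy of $P$, and its Lubell mass is at least $\frac12\lfloor\log k/(3\log n)\rfloor$. If $k<n^3$, we take a single layer instead.
\end{proof}

The second construction is due to Fox \cite{fox}; the bound is recorded in \cite{ck,tomon}. We include the argument, since induced copies need not have distinct coordinates.

\begin{lemma}
Let $t$ be large and let $P=[t]^2$. There are $k\leq2^t$ and $\f\subseteq[k]^2$ with no induced copy of $P$, such that $l(\f)\geq|\f|/w(k,2)\geq2^{\Omega(t)}$.
\end{lemma}

\begin{proof}
Let $r=\lfloor t/10\rfloor$ and $k=2^{r-1}$. The dyadic intervals of $[k]$ form a binary tree with $r$ levels. Delete from $[k]^2$ each product of two dyadic intervals, independently with probability $4/t$, and let $\f$ be what remains. Its expected density is $(1-4/t)^{r^2}\geq e^{-r/2}$.

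At most $4^t$ subtrees with $t$ nodes contain the root. So, except with probability $16^te^{-4t}\leq e^{-t}$, for any two such subtrees we have deleted the product of a node of the first and a node of the second. Some outcome with this property has density at least $e^{-r/2}-e^{-t}$, and so has $|\f|/k\geq2^{\Omega(t)}$.

Suppose that $\psi$ is an induced embedding of $[t]^2$ in this $\f$. For each $a<t$, some coordinate $i$ satisfies $\psi(a,t)_i<\psi(a+1,1)_i$, and hence $\psi(1,t)_i<\psi(t,1)_i$. For each $b<t$, some coordinate $i$ satisfies $\psi(t,b)_i<\psi(1,b+1)_i$, and hence $\psi(t,1)_i<\psi(1,t)_i$. So one coordinate serves for every $a$, and the other for every $b$. We thus find $t$ disjoint intervals in each coordinate such that all $t^2$ products meet $\f$.

Disjoint intervals have distinct smallest dyadic supersets. These supersets and their ancestors form two subtrees containing the root, each with at least $t$ nodes, for which no product was deleted. This is a contradiction.
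\end{proof}

As $|P|=t^2$ and $\log k=O(t)$, neither bound in Theorem \ref{main} holds with an exponent below $1/2$. We do not know whether $\exp(m^{1/2+\epsilon})$ can be replaced by $\exp(O(\sqrt m))$.

\begin{thebibliography}{99}
\bibitem{anderson} I. Anderson, \emph{Combinatorics of Finite Sets}, Oxford University Press, 1987.
\bibitem{bmm} S. G. Bobkov, A. Marsiglietti and J. Melbourne, Concentration functions and entropy bounds for discrete log-concave distributions, \emph{Combin. Probab. Comput.} 31 (2022).
\bibitem{ck} J. Cibulka and J. Kyn\v{c}l, Better upper bounds on the F\"uredi--Hajnal limits of permutations, arXiv:1607.07491.
\bibitem{es} B. Efron and C. Stein, The jackknife estimate of variance, \emph{Ann. Statist.} 9 (1981).
\bibitem{fox} J. Fox, Stanley--Wilf limits are typically exponential, arXiv:1310.8378.
\bibitem{geneson} J. Geneson, Typical growth of the F\"uredi--Hajnal and Stanley--Wilf limits, arXiv:2610.02707.
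\bibitem{gt} J. T. Geneson and P. M. Tian, Extremal functions of forbidden multidimensional matrices, arXiv:1506.03874.
\bibitem{kimvu} J. H. Kim and V. H. Vu, Concentration of multivariate polynomials and its applications, \emph{Combinatorica} 20 (2000).
\bibitem{km} M. Klazar and A. Marcus, Extensions of the linear bound in the F\"uredi--Hajnal conjecture, \emph{Adv. in Appl. Math.} 38 (2007).
\bibitem{lumilans} L. Lu and K. G. Milans, Set families with forbidden subposets, \emph{J. Combin. Theory Ser. A} 136 (2015).
\bibitem{mt} A. Marcus and G. Tardos, Excluded permutation matrices and the Stanley--Wilf conjecture, \emph{J. Combin. Theory Ser. A} 107 (2004).
\bibitem{meroueh} A. M\'eroueh, Lubell mass and induced partially ordered sets, arXiv preprint, 2015.
\bibitem{mp} A. Methuku and D. P\'alv\"olgyi, Forbidden hypermatrices imply general bounds on induced forbidden subposet problems, arXiv:1408.4093.
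\bibitem{mpx} G. L. Miller, R. Peng and S. C. Xu, Parallel graph decompositions using random shifts, \emph{Proceedings of SPAA}, 2013.
\bibitem{rt} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proceedings of SODA}, 2012.
\bibitem{tomon} I. Tomon, Forbidden induced subposets in the grid, arXiv:1705.09551.
\bibitem{tomonheight} I. Tomon, Forbidden induced subposets of given height, arXiv:1708.07711.
\end{thebibliography}

\end{document}
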